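\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{proposition}[theo]{Proposition}
\newtheorem{corollary}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{example}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title{Finitely generated real ideals of smooth functions are closed}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finitely generated real ideal of smooth functions on a manifold is automatically closed, and that it contains every smooth function vanishing on its zero set. Thus the real Nullstellensatz holds in the same form as for polynomials, and the closedness hypothesis in Bochnak's conjecture can be dropped. The result is deduced from a closed range theorem for multiplication operators on the Schwartz space.
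\end{abstract}

\section{Introduction.}

An ideal $I$ of a commutative ring is \emph{real} if $h_1^2+\dots+h_p^2\in I$ implies $h_1,\dots,h_p\in I$. An ideal of an algebra of real functions has the \emph{zero property} if it contains every function of the algebra that vanishes on its zero set. Such an ideal is real, and for polynomials the converse is the real Nullstellensatz of Dubois and Risler (see \cite[Chapter 4]{bcr}). In the Fr\'echet algebra $C^\infty(M)$ there is a second necessary condition, namely that the ideal be closed. This condition is delicate even for principal ideals, where it is dual to the division of distributions. It holds for finitely many analytic generators and fails for $y^2+e^{-1/x^2}$ (\cite{malgrange,tougeron}).

Bochnak \cite{bochnak} conjectured in 1973 that a finitely generated ideal of $C^\infty(M)$ has the zero property if it is real \emph{and closed}, and he proved this for analytic generators (see also Adkins and Leahy \cite{al}). Risler \cite{risler} obtained the Nullstellensatz in dimension two and, for certain ideals, in dimension three. Acquistapace, Broglia and Nicoara \cite{abn} proved it in every dimension for finitely generated ideals which are closed, convex and radical. In the results valid in all dimensions, closedness is assumed, or a closure is taken, or the generators are analytic. To our knowledge it has remained open whether realness alone forces a finitely generated ideal to be closed.

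In this paper we show that it does. We first work in the Schwartz space and prove that a multiplication operator whose range is a real ideal has closed range (Theorem \ref{th:closed}). We then identify the range (Theorem \ref{th:schwartz}) and conclude that a finitely generated ideal of $C^\infty(M)$ has the zero property if and only if it is real (Theorem \ref{th:main}). This contains the statement conjectured by Bochnak, but the main point is that no topological hypothesis is made.

Our starting point is the method of Galbis and Jord\'a \cite{gj}. They turn a qualitative property of an operator on the Schwartz space into power inequalities by summing a series of rescaled counterexamples, and they obtain closed range from local solvability together with polynomial bounds. We apply the first device to realness in Section 2. The rest of the work consists in extracting polynomial bounds from the resulting inequality. For this we borrow Robinson's asymptotic numbers \cite{lr}, the diagrams of initial exponents as used by Bierstone and Milman \cite{bm}, and the idea of Tougeron and Merrien of studying closed ideals through free resolutions (see \cite{tougeron}). In the last section we also use a device of Thom \cite{thom}.

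All functions are real valued, $|x|$ is the maximum norm, and $Q(x,r)$ is the closed cube of centre $x$ and radius $r$. The topology of $S=S(\R^n)$ is given by the norms
$$\pi_m(u)=\sup_{x\in\R^n}\sup_{|\beta|\le m}(1+|x|)^m|\partial^\beta u(x)|,$$
and $\mathcal O_M$ is the space of smooth functions each of whose derivatives has polynomial growth. We fix $f=(f_1,\dots,f_k)\in\mathcal O_M^k$ and denote by $I$ the range of
$$M_f:S^k\to S,\qquad a\mapsto a\cdot f=a_1f_1+\dots+a_kf_k.$$
Let $\Lambda_\nu(x)$ be the matrix of the map $j_x^\nu a\mapsto j_x^\nu(a\cdot f)$ between jets of order $\nu$. We say that $u$ belongs \emph{formally} to $I$ at $x$ if $j_x^\nu u$ is in the range of $\Lambda_\nu(x)$ for every $\nu$. By Krull's theorem this means that the Taylor series of $u$ at $x$ is in the ideal generated by those of the $f_i$. \emph{In Sections 2 to 5 we assume that $I$ is a real ideal of $S$.}

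\section{An estimate for real ideals.}

We begin by making the hypothesis quantitative. The series below plays the role of the series of bumps in \cite[Theorem 2.3]{gj}. Its terms need not have disjoint supports, so we control the mixed products by a gliding hump.

\begin{lemma}\label{le:estimate}
For all $m,p$ there are $l,C$ with the following property. If $h\in S^p$, $a\in S^k$ and $h_1^2+\dots+h_p^2=a\cdot f$, then $h_1=b\cdot f$ for some $b\in S^k$ with
$$\pi_m(b)\le C\big(\pi_l(h)+\pi_l(a)^{1/2}\big).$$
\end{lemma}

\begin{proof}
Give $I$ the Fr\'echet topology of $S^k/\ker M_f$ and put $q(u)=\inf\{\pi_m(b):u=b\cdot f\}$. Suppose the assertion is false. Using the rescaling $(h,a)\mapsto(\lambda h,\lambda^2a)$, we choose inductively pairs $(h^j,a^j)$ as in the statement and, by realness, representations $h_i^j=b_i^j\cdot f$, so that
$$q(h_1^j)>j,\qquad \pi_j(h^j),\ \pi_j(a^j),\ \pi_j(h_i^jb_i^{j'})\le4^{-j}\quad(j'<j).$$
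For $t\in\ell^\infty$ put $H_i=\sum_jt_jh_i^j$. Then
$$\sum_iH_i^2=\Big(\sum_jt_j^2a^j+2\sum_i\sum_{j'<j}t_jt_{j'}h_i^jb_i^{j'}\Big)\cdot f,$$
and all the series converge in $S$. Hence $H_1\in I$. The linear map $\ell^\infty\to I$, $t\mapsto H_1$, has closed graph, so it is continuous. This contradicts $q(h_1^j)>j$.
\end{proof}

\section{Taylor expansions at a given scale}

To keep track of polynomial bounds we use a nonstandard extension ${}^*\R$, saturated for families of the cardinality of the continuum. Orders of derivatives and the letters $\delta,N,\nu,m,l$ are standard unless we say otherwise. For $0<b<1$ we write $a\ll b$ if $|a|\le b^N$ for every $N$.

Fix a positive infinitesimal $\rho$, the \emph{scale}. A number $a\in{}^*\R$ is called
\begin{itemize}
\item \emph{moderate} if $|a|\le\rho^{-N}$ for some $N$, and \emph{bounded} if $|a|\le\rho^{-\delta}$ for every $\delta>0$;
\item \emph{small} if $|a|\le\rho^\delta$ for some $\delta>0$, and \emph{negligible} if $a\ll\rho$.
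\end{itemize}
A \emph{radius} is a number $0<r<1$ which is not small, and \emph{near $x$} means on $Q(x,r)$ for some radius $r$. By saturation, countably many radii have a radius as a lower bound, and countably many negligible numbers have a negligible upper bound.

The bounded numbers modulo the negligible ones form a valuation ring $O$ of rank one, which is $\rho$-adically complete by saturation. Its maximal ideal $\m$ consists of the small numbers. Its field of fractions $L$ consists of the moderate numbers modulo the negligible ones. Both $L$ and $K=O/\m$ are ordered fields. We put $R=O[[X_1,\dots,X_n]]$ and write $u\mapsto\bar u$ for the reduction $R\to K[[X]]$.

\begin{definition}
$\A=\A(x,\rho)$ is the ring of internal smooth functions on cubes $Q(x,r)$, with $r$ a radius, whose derivatives of all orders are bounded. Two functions are identified if they agree near $x$. Taylor expansion at $x$ is denoted by $T:\A\to R$.
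\end{definition}

If $u\in\A$ and $u(x)$ is positive and not small, then $u$ is the square of a unit. If $x$ is bounded then $f\in\A^k$, and we write $(f)\A$ and $(f)R$ for the ideals generated by the $f_i$ and by the $Tf_i$.

\begin{lemma}\label{le:taylor}
Let $x$ be bounded.
\begin{itemize}
\item[(i)] Every element of $R$ is the image under $T$ of a polynomial, whose degree can be bounded by any given infinite integer. If $Tu=0$, then $u$ and all its derivatives are negligible near $x$.
\item[(ii)] The ideal $(f)\A$ is real.
\item[(iii)] If $u\in(f)R$ and $\bar u=0$, then for every $m$ there is $b\in\m[X]^k$ with $u-b\cdot Tf\in(X)^m$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Extend representatives $c_\beta$ of the coefficients to an internal family. By overspill, $|c_\beta|\le\rho^{-1/D}$ for $|\beta|\le D$ whenever the infinite integer $D$ is small enough. Take $\sum_{|\beta|\le D}c_\beta(\cdot-x)^\beta$. If $Tu=0$, Taylor's formula bounds the derivatives of order at most $N$ by $\rho^N$ on every cube $Q(x,\rho^\delta)$. By overspill this bound holds near $x$, and one radius serves for all $N$.

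(ii) Let $\sum h_i^2=a\cdot f$ in $\A$. Take a cut-off function $\chi$ with bounded derivatives, equal to $1$ near $x$ and supported where this identity holds. By transfer of Lemma \ref{le:estimate}, for every $m$ there is an internal $b$ with $\chi h_1=b\cdot f$ and $\pi_m(b)\le\rho^{-1/m}$. Overspill gives the same for an infinite $m$, and then $b\in\A^k$.

(iii) Lift $u$ to a function $u=a\cdot f$ with $a\in\A^k$. Let $l$ correspond to $m$ and $p=1$ in Lemma \ref{le:estimate}. Choose $s=\rho^\delta$ so that $|\partial^\beta u(x)|\le s^{l+3}$ for $|\beta|\le l+2$, and a cut-off function $\chi=\chi_0((\cdot-x)/s)$ with $\chi_0$ standard and equal to $1$ around $0$. By Taylor's formula, $\pi_l(\chi u)$ and $\pi_l(\chi^2ua)$ are at most $s^2$. Since $(\chi u)^2=\chi^2ua\cdot f$, we get $\chi u=b\cdot f$ with $\pi_m(b)\le2Cs$. Take the Taylor polynomial of $b$ at $x$.
\end{proof}

For the next result we recall the division theorem of Grauert and Hironaka (cf.\ \cite{bm}). Give $\N^n\times\{1,\dots,a\}$ an order of type $\omega$ compatible with translations. The \emph{diagram} of a submodule of $K[[X]]^a$ is the set of first exponents of its nonzero elements. It is a finite union of sets $\alpha_i+\N^n$, $1\le i\le s$. Let $\Delta$ be its complement and put
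$$\Delta_i=\{\beta\in\N^n:\ \alpha_i+\beta\notin\alpha_j+\N^n\text{ for all }j<i\}.$$
Let $A$ be an $\eps$-adically complete ring, where $\eps=0$ is allowed. Suppose that $g_i\in A[[X]]^a$ has coefficient $1$ at $\alpha_i$ and that its earlier coefficients lie in $\eps A$. Then each $u\in A[[X]]^a$ can be written uniquely as
\begin{equation}\label{eq:division}
u=\sum_iq_ig_i+r(u),\qquad \supp q_i\subset\Delta_i,\quad \supp r(u)\subset\Delta.
\end{equation}
Indeed, the map $(q,r)\mapsto u$ is unitriangular modulo $\eps$ and is inverted by a geometric series. This also shows that, modulo $\eps^N$, each coefficient of $q_i$ and of $r(u)$ depends on finitely many coefficients of $u$. When $A=O$, we write $O^\Delta$ for the module of series supported in $\Delta$.

\begin{proposition}\label{pr:flat}
Let $x$ be bounded and let $\Delta$ be the complement of the diagram of $\overline{(f)R}$. Then $R=(f)R\oplus O^\Delta$. In particular, $R/(f)R$ has no $O$-torsion. Moreover, there is a complex of finite free $R$-modules
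$$F:\quad 0\to F_{n+1}\xrightarrow{\varphi_{n+1}}\dots\to F_1\xrightarrow{\varphi_1}F_0=R,\qquad \varphi_1(F_1)=(f)R,$$
whose reduction is acyclic.
\end{proposition}

\begin{proof}
Choose $g_i\in(f)R$ as in (\ref{eq:division}), with $\eps\in\m$. Fix $\beta\in\Delta$ and let $\lambda(a)$ be the coefficient of $X^\beta$ in $r(a\cdot Tf)$. Suppose that the ideal $\lambda(R^k)$ is not contained in $\rho^NO$. It is finitely generated modulo $\rho^N$, so it is generated by one value $c=\lambda(a)$. The series $u=r(a\cdot Tf)$ lies in $(f)R\cap O^\Delta$, and hence $\bar u=0$. Take the coefficient of $X^\beta$ in $r(u)=u$ and use Lemma \ref{le:taylor}(iii) with $m$ large. This gives $c\in c\,\m+\rho^NO$, which is impossible. So $\lambda=0$, and the first assertion follows.

We construct $F$ by Schreyer's method. Suppose that a submodule $E\subset R^a$ satisfies $R^a=E\oplus O^\Delta$, where $\Delta$ is the complement of the diagram of $\bar E$. Choose $g_1,\dots,g_s\in E$ as in (\ref{eq:division}). They generate $E$, and their module of relations $E'$ satisfies $R^s=E'\oplus O^{\Delta'}$ with $\Delta'=\bigcup_i\Delta_i\times\{i\}$. The same decomposition holds for the relations among the $\bar g_i$. Therefore $\bar E'$ is the whole module of these relations.

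Order the pairs $(\beta,i)$ according to $\alpha_i+\beta$, putting the larger $i$ first in case of a tie. The first term of a relation must be cancelled, so its exponent is not in $\Delta'$. Since $\bar E'+K^{\Delta'}$ is the whole space, $\Delta'$ is exactly the complement of the diagram of $\bar E'$. We can thus iterate. After $n$ steps the module of relations over $K[[X]]$ is free, and we define $\varphi_{n+1}$ by lifting a basis of it to $\ker\varphi_n$.
\end{proof}

\section{Positive functions with small values}

Realness only gives information about sums of squares, whereas we shall meet functions which are merely positive. The purpose of this section is to find a point and a scale at which positivity can be detected algebraically. For the semialgebraic facts that we use we refer to \cite{bcr}.

\begin{lemma}\label{le:generic}
For every $D$ there is $C$ with the following property. Let $\phi$ be a semialgebraic function of complexity at most $D$ on a cube of radius $r$ in $\R^e$, $e\le n$. On some subcube of radius $r/C$, either $\phi=0$, or $\phi$ is smooth and
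$$0<\sup|\phi|\le2\inf|\phi|,\qquad |\partial^\beta\phi|\le Cr^{-|\beta|}|\phi|\quad(|\beta|\le D).$$
\end{lemma}

\begin{proof}
We may take $r=1$; all degrees and constants below depend only on $D$ and $n$. The function $\phi$ is continuous off the zero set of a nonzero polynomial, and it is a root of a square-free polynomial $\sum a_j(t)Y^j$. Consider the first polynomial, the discriminant of the second, and the nonzero $a_j$. Normalize them and use the compactness of the unit sphere in a space of polynomials. This gives a complex polydisc of radius at least $1/C$, with real centre and with real part inside the cube, on which the modulus of each of them varies by a factor at most $2$.

There $\phi$ extends to a holomorphic simple root, which vanishes everywhere or nowhere. In the second case two of the terms $a_j\phi^j$ have comparable nonzero moduli at each point. So $|\phi|$ is everywhere comparable to one of boundedly many constants, and by connectedness it is comparable to a single one. Apply the Cauchy estimates and shrink the cube.
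\end{proof}

Let $C_\nu$ be the set of triples $(P,s,\eps)$, where $P$ is a real polynomial of degree less than $\nu$ in a given number of variables, such that
\begin{equation}\label{eq:cone}
P(z)\ge|z|^{\nu-1}+\eps\qquad\text{whenever }|z|<s.
\end{equation}
This set is closed and semialgebraic. So it is a finite union of sets, each given by finitely many polynomial inequalities $\Phi\ge0$ (\cite[Theorem 2.7.2]{bcr}). By Tarski's principle the same inequalities describe (\ref{eq:cone}) over every real closed extension of $\R$. We also recall that a real ideal is the intersection of the real prime ideals containing it. It is therefore an intersection of kernels of homomorphisms into real closed fields.

\begin{proposition}\label{pr:selection}
Let $D$ be an infinite integer, and let $r_0>0$ satisfy $\Gamma(D)\le1/r_0$ for every standard function $\Gamma:\N\to\N$. Let $\theta$ be an internal polynomial of degree at most $D$ such that $\theta(x)\ll r_0$ and
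$$\theta\ge\tau>0,\qquad|\partial^\beta\theta|\le1/r_0\qquad\text{on }Q(x,r_0),\text{ for every }\beta.$$
Then there are $x'\in Q(x,r_0/2)$ and $\tau\le\sigma\ll r_0$ such that, at the scale $\sigma$,
\begin{itemize}
\item[(i)] $\theta(x')$ is small and $\theta\ge\sigma^2$ near $x'$;
\item[(ii)] every real ideal of $\A(x',\sigma)$ which contains $\theta$ contains $\sigma$.
\end{itemize}
\end{proposition}

\begin{proof}
We take $x=0$. Call an internal semialgebraic function \emph{simple} if its complexity is at most $\Gamma(D)$ for some standard $\Gamma$. Suppose that countably many simple functions are given on a cube of radius $r\le r_0$. Repeated use of Lemma \ref{le:generic} and saturation give a subcube of radius $r^2$ on which each of them either vanishes or satisfies
\begin{equation}\label{eq:regular}
0<\sup|\phi|\le2\inf|\phi|,\qquad|\partial^\beta\phi|\le r^{-|\beta|-1}|\phi|.
\end{equation}
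We refer to the passage to this subcube as \emph{regularizing} the functions.

Put $\kappa=r_0/(2n+4)$ and $Q_e=Q(0,(e+1)\kappa)$. Say that $e\in\{0,\dots,n\}$ is \emph{attained} if the following holds after a permutation of the coordinates, written $(t,y)\in{}^*\R^e\times{}^*\R^{n-e}$. There are a cube $W\subset{}^*\R^e$ of radius $r\le r_0$ and a number $\sigma_0\ll r$ such that each $t\in W$ is the projection of a point of $Q_e$ at which $\theta\le\sigma_0$. By hypothesis $0$ is attained. Let $e$ be the largest attained integer.

\smallskip
\emph{Step 1: choice of the scale.} Let $w$ be the distance to the complement of $Q_{e+1}$. Choose an infinite integer $D'\le D$ with $\sigma_0\le\kappa^{2D'}$. For $t\in W$ let $y(t)$ minimize $\theta(t,\cdot)/w(t,\cdot)^{D'}$ on the set where $w>0$. By semialgebraic choice we may take $y(t)$ simple. Let $\mu(t)$ and $\omega(t)$ be the values of $\theta$ and $w$ at $(t,y(t))$. Since $w\ge\kappa$ on $Q_e$,
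\begin{equation}\label{eq:minimum}
\mu\le\sigma_0^{1/2}\omega^{D'},\qquad \theta(t,y(t)+z)\ge2^{-D'}\mu(t)\quad\text{for }|z|\le\omega(t)/2.
\end{equation}
From now on we regard $\theta$ as a function of $t$ and $z=y-y(t)$. Let $P_\nu(t,z)$ be its Taylor polynomial in $z$ of degree less than $\nu$. Then
\begin{equation}\label{eq:remainder}
|\theta-P_\nu|\le\tfrac12|z|^{\nu-1}\qquad\text{for }|z|\le s_0(t):=\min(\omega(t)/2,\,r_0^2).
\end{equation}
Let $Y_\nu(t)$ be the set of $s\in(0,s_0(t)]$ such that $|P_\nu(t,z)|\le s^{\nu-1}$ for some $z$ with $|z|=s$. It is the union of a standard number of intervals, whose endpoints are simple functions of $t$.

Regularize all these endpoints, together with $\mu$, $\omega$ and the coordinates of $y(t)$. Call the new cube $W$ again and put $\sigma=\inf_W\mu$. Then $\tau\le\sigma\ll r_0$. In the rest of the proof the scale is $\sigma$. By (\ref{eq:minimum}), $r$ and $s_0(t)$ are radii, and $\theta\ge2\sigma^2$ for $|z|\le s_0(t)$. Hence (i) holds at $(t_0,y(t_0))$ whenever $W$ contains all points near $t_0$.

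\smallskip
\emph{Step 2: a \L ojasiewicz inequality in $z$.} Each endpoint of $Y_\nu$ is small either on all of $W$ or nowhere on $W$. So for each $\nu$ there are $\delta_\nu>0$ and a radius $s_\nu\le\inf s_0$ such that the interval $(\sigma^{\delta_\nu},s_\nu)$ is either contained in all the sets $Y_\nu(t)$ or disjoint from all of them.

Suppose that the first alternative holds for every $\nu$, so that $e<n$. Take a radius $s\le r^2$ with $2s<s_\nu$ for all $\nu$. By (\ref{eq:remainder}),
$$\sigma_1:=\sup_{t\in W,\ s\le s'\le2s}\ \min_{|z|=s'}\theta\ \ll\ s.$$
At a point where the minimum is reached, $z_i=\pm s'$ for some $i$. The first possible choice of $i$ and of the sign is a simple function of $(t,s')$, so it is constant on a cube of radius $s^2/4$. By (\ref{eq:regular}), the image of this cube under $(t,s')\mapsto(t,y_i(t)\pm s')$ contains a cube of radius $s^4$. Thus $e+1$ is attained, a contradiction.

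Hence for some $\nu_0$ and $s=s_{\nu_0}$ we have $\theta\ge\frac12|z|^{\nu_0-1}$ when $\sigma^{\delta_{\nu_0}}<|z|<s$. Since also $\theta\ge2\sigma^2$, for large $\nu$ we get $\theta\ge2|z|^{\nu-1}+\sigma^2$ for all $|z|<s$. By (\ref{eq:remainder}),
$$(P_\nu(t,\cdot),s,\sigma^2)\in C_\nu\qquad(t\in W).$$

\emph{Step 3: proof of (ii).} Regularize the functions $\Phi(P_\nu(t,\cdot),s,\sigma^2)$, where $\Phi$ runs over the polynomials describing $C_\nu$. Let $t_0$ be the centre of the resulting cube and put $x'=(t_0,y(t_0))$. By (\ref{eq:regular}), those of these functions which are nonnegative at $t_0$ are squares in $\A=\A(x',\sigma)$.

Let $\alpha$ be a homomorphism from $\A$ to a real closed field with $\alpha(\theta)=0$. Then the image of $(P_\nu,s,\sigma^2)$ satisfies (\ref{eq:cone}). Moreover $|\alpha(z)|<\alpha(s)$, because $s\pm z_i$ are squares of units. Consequently
$$\alpha(P_\nu(t,z))\ge|\alpha(z)|^{\nu-1}+\alpha(\sigma)^2.$$
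On the other hand $\theta-P_\nu=\sum_{|\beta|=\nu}z^\beta h_\beta$, where $h_\beta\in\A$ and $2/r_0\pm h_\beta$ are squares. As $s\le r_0^2$, this gives $|\alpha(P_\nu(t,z))|\le|\alpha(z)|^{\nu-1}$. Hence $\alpha(\sigma)=0$, and (ii) follows.
\end{proof}

\section{Closed range multiplication operators}

We first show that membership in $(f)R$ is decided at real points. This fails, for instance, for the ideal generated by $X_1^2+\rho$, whose zeros are close to the real space without being real. Such components are the obstruction to closed range. In one variable it is measured by the conditions of Bonet, Frerick and Jord\'a \cite{bfj}.

We need some commutative algebra. For a complex $F$ as in Proposition \ref{pr:flat}, over any ring, let $J_c$ be the ideal generated by the minors of $\varphi_c$ of size $\sum_{j\ge c}(-1)^{j-c}\operatorname{rank}F_j$. By the criterion of Buchsbaum, Eisenbud and Northcott (\cite[Theorem 9.1.6]{bh}), $F$ is acyclic if and only if each $J_c$ has grade at least $c$. No Noetherian hypothesis is needed, and the condition holds when $J_c$ is the unit ideal or contains a regular sequence of length $c$.

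The rings $R_d=O[[X_1,\dots,X_d]]$ are integrally closed domains, because $O$ is completely integrally closed (\cite[V, \S1.4]{bourbaki}). They satisfy the Weierstrass division theorem, since they are complete for each ideal $(\rho^\delta,X)$. The usual deduction of the preparation theorem then shows that $R/J$ is finite over $R_d$ whenever $K[[X]]/\bar J$ is finite over $K[[X_1,\dots,X_d]]$.

For the complex of Proposition \ref{pr:flat}, a proper ideal $\bar J_c$ has height at least $c$. Put $d=n-c$. After a rational linear change of coordinates, which may depend on $c$, the ring $R/J_c$ is therefore finite over $R_d$. So $J_c$ contains distinguished polynomials $G_j\in R_d[X_j]$, $d<j\le n$. We call $G=(G_{d+1},\dots,G_n)$ the \emph{Weierstrass system} of $J_c$, and we write $X''=(X_{d+1},\dots,X_n)$. It is a regular sequence, and $R/G=R_d[X'']/G$ is finite and free over $R_d$. In particular, $F$ is a resolution of $E=R/(f)R$.

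\begin{proposition}\label{pr:real}
Let $x$ be bounded and let $u\in\A(x,\rho)$ satisfy $Tu\notin(f)R$. Then there is $x'$, with $|x'-x|$ small, such that the Taylor series of $u$ at $x'$ is not in the ideal of $L[[X]]$ generated by those of the $f_i$.
\end{proposition}

\begin{proof}
If $(f)R=0$ take $x'=x$. Otherwise $\overline{(f)R}\neq0$ by Proposition \ref{pr:flat}, and $J_1=(f)R$.

\smallskip
\emph{Step 1: a component on which $u$ survives.} Let $P$ be a prime of $R$ minimal over the annihilator of $Tu$ in $E$. Then $Tu\ne0$ in $E_P$, and any finitely many elements of $P$ kill some nonzero multiple of $Tu$ in $E_P$. Let $c$ be the largest index with $J_c\subset P$, and let $G$ be the Weierstrass system of $J_c$. The complex $F_P$ splits above degree $c$, so $E_P$ has projective dimension at most $c$.

We claim that $P\cap R_d=0$. If $0\ne b\in P\cap R_d$, then $(G,b)$ is a regular sequence. By the Koszul complex, $\Tor_{c+1}(R/(G,b),E_P)$ is the submodule of $E_P$ killed by $(G,b)$. This submodule is nonzero, a contradiction. In the same way we have natural isomorphisms
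\begin{equation}\label{eq:tor}
H_c(F\otimes R/G)=(0:_EG),\qquad H_j(F\otimes R/G)=0\quad(j>c).
\end{equation}

The domain $R/P$ is a finite extension of $R_d$. Let $z^1,\dots,z^e$ be the conjugates of $X''\bmod P$ over $\Frac R_d$. As in the construction of the Chow form, put
$$\lambda_j=(1,j,\dots,j^{c-1}),\qquad h_j=\prod_{i=1}^e\lambda_j\cdot(X''-z^i),\qquad\theta=\sum_{j=1}^{ec}h_j^2.$$
Since $R_d$ is integrally closed, $h_j$ and $\theta$ belong to $P\cap R_d[X'']$.

\smallskip
\emph{Step 2: change of point and scale.} Fix a countable subring $B_0\subset R$, stable under differentiation, which contains $\mathbb Q[X]$, the $Tf_i$, the entries of the $\varphi_j$, and the coefficients of the $h_j$ and of all the Weierstrass systems. We also require it to contain the coefficients of finitely many identities which express
\begin{itemize}
\item the entries of $\varphi_1$ and the $Tf_i$ in terms of each other;
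\item the Weierstrass system of each $J_j$ (or $1$, if $J_j=R$) in terms of the minors;
\item each generating minor of $J_c$ as a combination of $G$ plus a polynomial in $P\cap R_d[X'']$.
\end{itemize}
Let $B$ be $B_0$ or $R$, and put $B_d=B\cap R_d$. Let $R'=O'[[X]]$, where $O'$ is either $L$ or the valuation ring of some scale. Suppose that $\psi:B\to R'$ is a homomorphism which commutes with differentiation, that $\psi(X)=X+\xi$ with $\xi\in(O')^n$, and that $\psi(\theta)$ is not a unit.

The image of each Weierstrass system consists of monic polynomials, so it is a regular sequence or generates the unit ideal. Hence $\psi F$ is a resolution of $E'=R'/(\psi Tf)$.

\smallskip
\noindent\emph{Claim.} There is a prime $P'\subset R'$ with $P'\cap R_d'=0$ which contains $\psi(P\cap B_d[X''])$.

\smallskip
\noindent\emph{Proof of the claim.} The $z^i$ are integral over $B_d$, so $\psi|_{B_d}$ extends to $B_d[z^1,\dots,z^e]$ with values in an algebraic closure of $\Frac R'_d$. Put $\zeta^i=\psi(z^i)-\xi''$ and let $\mathfrak M$ be a maximal ideal of $R_d'[\zeta^1,\dots,\zeta^e]$. The residue field of $R'$ is ordered, so no $\psi(h_j)$ is a unit. Thus for each $j$ there is $i$ with $\lambda_j\cdot\zeta^i\in\mathfrak M$. Some $i$ occurs for $c$ values of $j$, and by Vandermonde's determinant all coordinates of this $\zeta^i$ lie in $\mathfrak M$.

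By Weierstrass preparation, $R'/\psi G$ is the localization of $R'_d[X'']/\psi G$ at the origin. So the substitution $X''=\zeta^i$ defines a homomorphism from $R'/\psi G$ to $R_d'[\zeta^1,\dots,\zeta^e]_{\mathfrak M}$. Its kernel gives $P'$, and the claim is proved.

In particular, $P'$ contains $\psi G$, $\psi(\theta)$ and the images of the minors generating $J_c$. The analogue of (\ref{eq:tor}) holds over $R'$, and the local ring $A'=(R'/\psi G)_{P'}$ is Artinian.

\smallskip
\emph{Step 3: $\theta$ has a real zero.} Suppose that $\theta(\xi)=0$ for some $\xi\in\m^n$, and put $x'=x+\xi$. Let $\psi:R\to L[[X]]$ be the expansion at $\xi$. It is injective, so $\psi^{-1}(P')$ contains $P$ and meets $R_d$ in $0$. Hence $\psi^{-1}(P')=P$. The ring $A'$ arises from $(R/G)_P$ by the field extension $\Frac R_d\subset\Frac R'_d$ followed by a localization, so it is faithfully flat over $(R/G)_P$. By (\ref{eq:tor}), the map $E_P\to E'_{P'}$ is injective on the elements killed by $G$. One of these is a nonzero multiple of $Tu$. Thus $\psi(Tu)\ne0$ in $E'$, as required.

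\smallskip
\emph{Step 4: $\theta$ has no zero in $\m^n$.} We show that this cannot happen. By saturation there is an infinite integer $D$ with $\Gamma(D)\le\log(1/\rho)$ for all standard $\Gamma$. Choose lifts to $\A$ of the elements of $B_0$, the lift of $\theta$ being a polynomial of degree at most $D$, again called $\theta$.

These lifts respect sums, products and derivatives, and agree with $f$ and with the coordinates centred at $x$, up to countably many errors in $\ker T$. By Lemma \ref{le:taylor}(i), all the errors and all their derivatives are at most $\rho^H$ on one cube near $x$, for some infinite $H$. Put $\tau=\rho^{\sqrt H}$. On every cube $Q(x,\rho^\delta)$ the function $\theta$ is positive and nowhere negligible, so $\theta\ge\tau$ there. By overspill, $\theta\ge\tau$ near $x$.

Choose a radius $r_0$ so that all this holds on $Q(x,r_0)$, and so that $1/r_0$ bounds $\log(1/\rho)$, $|x|$ and all derivatives of the lifts. Since $\theta\in P$, the number $\theta(x)$ is small, and hence $\theta(x)\ll r_0$. Let $x'$ and $\sigma$ be given by Proposition \ref{pr:selection}. At the scale $\sigma$ the lifts are bounded and the errors are negligible, because $\tau\le\sigma\ll r_0$. Therefore Taylor expansion at $x'$ defines a homomorphism $\psi:B_0\to R'$ as in Step 2, with $E'=R'/(f)R'$.

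By (\ref{eq:tor}), the complex $\psi F\otimes A'$ is exact in degrees above $c$. It is not exact in degree $c$. Otherwise the acyclicity criterion would make the image of $J_c$ the unit ideal of the Artinian ring $A'$. Hence $(0:_{E'}\psi G)_{P'}\ne0$. As $\theta$ is nilpotent in $A'$, it is a zero divisor on $E'$.

So there is $g\in\A'=\A(x',\sigma)$ such that
$$Tg\notin(f)R',\qquad\theta g=a\cdot f+v,\qquad Tv=0,$$
for some $a\in(\A')^k$ and $v\in\A'$. Since $\theta\ge\sigma^2$ near $x'$, the function $v/\theta$ is negligible there with all its derivatives. Replacing $g$ by $g-v/\theta$, we may assume that $v=0$. The ideal $\{h\in\A':hg\in(f)\A'\}$ contains $\theta$, and it is real by Lemma \ref{le:taylor}(ii). By Proposition \ref{pr:selection}(ii) it contains $\sigma$. Thus $\sigma Tg\in(f)R'$, which contradicts the absence of torsion in Proposition \ref{pr:flat}.
\end{proof}

Proposition \ref{pr:real} moves an obstruction from one scale to a finer one. We now check that this cannot go on indefinitely.

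\begin{proposition}\label{pr:residual}
Let $V$ be a convex subring of ${}^*\R$, with residue field $K_V$. Let $x\in V^n$, and let $0<r_1<1$ satisfy $1/r_1\in V$. Let $u$ be an internal smooth function on $Q(x,r_1)$ whose derivatives of all orders take values in $V$. Suppose that $j^\nu_yu$ is in the range of $\Lambda_\nu(y)$ for all $y\in Q(x,r_1)$ and all $\nu$. Then, in $K_V[[X]]$, the Taylor series of $u$ at $x$ lies in the ideal generated by those of the $f_i$.
\end{proposition}

\begin{proof}
To each counterexample $(V,x,u)$ we attach the sequence $(d_j)_j$ of the ranks of the matrices $\Lambda_j(x)$ over $K_V$. For an order compatible with the degree, $d_j$ counts the elements of degree at most $j$ in the diagram of the ideal.

There is no infinite strictly increasing chain of such sequences for the termwise order. Indeed, along a subsequence the diagrams converge pointwise to a diagram. The limit is finitely generated, so it is eventually contained in them, and the chain is then stationary. We may therefore take a counterexample with $(d_j)_j$ maximal.

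By Krull's theorem there is $\nu$ such that the augmented matrix $(\Lambda_\nu(x),j_x^\nu u)$ has a minor of size $d_\nu+1$ which is a unit of $V$. Let $\Theta$ be the sum of the squares of the minors of $\Lambda_\nu$ of size $d_\nu+1$. By the hypothesis on $u$, we have $\Theta>0$ wherever the chosen minor of the augmented matrix is nonzero. Thus $\rho=\Theta(x)$ is a positive nonunit of $V$, and every element of $V$ is bounded at the scale $\rho$.

For each $j$ choose also a minor of $\Lambda_j(x)$ of size $d_j$ which is a unit of $V$. There is $r\le r_1/2$, with $\rho\ll r$, such that all the chosen minors keep at least half their modulus on $Q(x,r)$. Take an infinite $D$ with $\rho\le r^{2D}$. Let $w$ be the distance to the complement of $Q(x,r)$, let $x_1$ minimize $\Theta/w^D$, and put $\rho_1=\Theta(x_1)$. Then
$$\rho_1\le\rho^{1/2}w(x_1)^D,\qquad \Theta\ge2^{-D}\rho_1\ge\rho_1^2\quad\text{on }Q(x_1,w(x_1)/2).$$

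We now use the scale $\rho_1$. Over $K$ the matrix $\Lambda_\nu(x_1)$ has rank at most $d_\nu$, while the augmented matrix has larger rank. Hence $Tu\notin(f)R$ at $x_1$. Proposition \ref{pr:real} gives a new counterexample $(V_2,x_2,u)$, where $V_2$ is the ring of moderate numbers and $|x_2-x_1|$ is small. At $x_2$ the chosen minors and $\Theta$ are units of $V_2$. So no rank has decreased and the rank of $\Lambda_\nu$ has increased. This contradicts maximality.
\end{proof}

\begin{theo}\label{th:closed}
Let $f\in\mathcal O_M^k$ and assume that the range $I$ of $M_f$ is a real ideal. If $u\in S$ belongs formally to $I$ at every point, then $u\in I$. In particular, $M_f$ has closed range.
\end{theo}

\begin{proof}
Apply Proposition \ref{pr:residual} with $V$ the ring of moderate numbers, and then Proposition \ref{pr:real}. This gives $Tu\in(f)R$ at every scale and every bounded point. Fix $\nu$ and consider the following assertion about $\delta>0$:
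\begin{quote}
for $0<\rho\le\delta$ and $|x|\le\rho^{-\delta}$ there is a vector $a_x$ of polynomials in $\cdot-x$, of degree at most $\nu$ and with coefficients at most $1/\rho$, such that $|j_x^\nu(u-a_x\cdot f)|\le\rho^\nu$.
\end{quote}
It holds for every infinitesimal $\delta$, hence for some standard $\delta\in(0,1)$, and by transfer it holds in $\R$. We decrease $\delta$ so that the derivatives of $f$ of order at most $\nu+1$ are $O(1/\rho)$ for $|x|\le2\rho^{-\delta}$.

Let $(\chi_x)_{x\in\rho\mathbb Z^n}$ be the dilate of a fixed partition of unity by translates of a test function, and put $b=\sum_{|x|\le\rho^{-\delta}}\chi_xa_x$. Taylor's formula and the rapid decay of $u$ give
$$\pi_l(b)\le C_\nu'\rho^{-2l-1},\qquad\pi_l(u-b\cdot f)\le C_\nu'\rho^{\nu-2l-1}\qquad(l\le\nu).$$
Take $\rho=2^{-j}$ and let $\nu$ tend to infinity slowly enough with $j$. We obtain $b_j\in S^k$, with $b_0=0$, such that $v_j=u-b_j\cdot f$ satisfies
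$$\pi_l(b_j)=O(2^{j(2l+2)}),\qquad\pi_l(v_j)=O(2^{-jN})\qquad\text{for all }l,N.$$
Consequently
$$u^2=\sum_j(v_j^2-v_{j+1}^2)=\Big(\sum_j(v_j+v_{j+1})(b_{j+1}-b_j)\Big)\cdot f,$$
and the last series converges in $S^k$. So $u^2\in I$, and $u\in I$ because $I$ is real. Finally, the functions which belong formally to $I$ at every point form a closed subspace of $S$.
\end{proof}

\begin{corollary}
If $f\in\mathcal O_M$ has a nowhere dense zero set and $fS$ is a real ideal, then every tempered distribution is the product of $f$ and a tempered distribution.
\end{corollary}

\begin{proof}
The operator $M_f$ is injective and has closed range, so its transpose is surjective.
\end{proof}

\section{The real Nullstellensatz}

It remains to pass from vanishing on the zero set to formal membership. The argument resembles that of Proposition \ref{pr:selection}, with Baire's theorem in place of Lemma \ref{le:generic}.

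\begin{theo}\label{th:schwartz}
Let $f\in\mathcal O_M^k$. The range $I$ of $M_f$ is a real ideal if and only if it consists of all the Schwartz functions which vanish on $f^{-1}(0)$.
\end{theo}

\begin{proof}
The condition is clearly sufficient. Let $I$ be real and let $g\in S$ vanish on $f^{-1}(0)$. Let $\Sigma\subset f^{-1}(0)$ be the closure of the set of points at which $g$ does not belong formally to $I$. By Theorem \ref{th:closed} it is enough to show that $\Sigma$ is empty. Suppose it is not. A \emph{piece} will mean a nonempty relatively open subset of $\Sigma$.

Following Thom, choose a piece contained in a submanifold of the least possible dimension, and local coordinates $(t,y)$ in which this submanifold is $\{y=0\}$. A smooth function of $t$ which vanishes on a subpiece is flat there. Otherwise one of its derivatives would vanish on that subpiece and have nonzero differential at one of its points, and the dimension could be lowered.

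Write $u_t\in\R[[y]]$ for the Taylor series of $u(t,\cdot)$ at $0$. By the last remark, $u$ is flat on a subpiece as soon as $u_t=0$ for all $t$ in it. Let $A$ be the ring of restrictions to the piece of smooth functions of $t$. By Borel's theorem, every element of $A[[y]]$ is the expansion of a smooth function. We shall shrink the piece several times.

\smallskip
\emph{Step 1: generators for the ideals $((f_t):g_t)$.} Put $\tilde f=(f,g)$. We may assume that the diagram of $(\tilde f_t)$ does not depend on $t$. To see this, choose by Dickson's lemma a maximal diagram $\mathcal N$ among those contained in all the diagrams over some subpiece, and pass to that subpiece. Suppose that the diagram at $t_1$ contains an exponent $\gamma\notin\mathcal N$. The number of exponents up to any given one is the rank of a matrix continuous in $t$. So on a smaller piece the diagrams agree up to $\gamma$ and have at least as many elements up to $\gamma$ as at $t_1$. They then share an exponent outside $\mathcal N$, contrary to maximality.

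Solving linear systems of constant rank, we find on a smaller piece elements $g_i=c_i\cdot\tilde f$, with $c_i\in A[[y]]^{k+1}$, to which (\ref{eq:division}) applies with $\eps=0$. Division commutes with evaluation at $t$, so each $a\cdot\tilde f$ has remainder zero. Let $q_i$ be its quotients. The map $a\mapsto a-\sum q_ic_i$ takes values in the relations of $\tilde f$ over $A[[y]]$, and at each $t$ it induces a continuous projection onto the relations of $\tilde f_t$.

Apply this map to the monomial vectors and take last components. Since ideals of $\R[[y]]$ are closed, we obtain smooth functions $\theta_1,\theta_2,\dots$ whose series $\theta_{i,t}$ generate $((f_t):g_t)$ for each $t$ in the piece. Moreover, each $\theta_ig$ belongs formally to $I$ on the piece.

\smallskip
\emph{Step 2: a \L ojasiewicz inequality in $y$.} Fix $t$ in the piece, and let $\theta_{1,t},\dots,\theta_{p,t}$ be generators. We claim that $\sum_{i\le p}\theta_i(t,y)^2\ge|y|^N$ for some $N$ and all sufficiently small $y$. If not, there is an infinitesimal $\eta\ne0$ such that the numbers $\theta_i(t,\eta)$, $i\le p$, are negligible at the scale $\rho=|\eta|$. Expansion at $\eta$ defines a homomorphism $\psi:\R[[y]]\to L[[y]]$ which maps $((f_t):g_t)$ into the maximal ideal.

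This homomorphism is flat. Indeed, let $\mathfrak p$ be the inverse image of the maximal ideal. By the Jacobian criterion for power series (\cite[\S30]{matsumura}), a regular system of parameters of $\R[[y]]_{\mathfrak p}$ has independent differentials modulo $\mathfrak p$. Its image is thus a regular sequence, and the local criterion of flatness (\cite[\S22]{matsumura}) applies.

It follows that $((\psi f_t):\psi g_t)$ is a proper ideal. But a cube of radius $\rho^2$ around $(t,\eta)$ does not meet ${}^*\Sigma$, and so $\psi g_t\in(\psi f_t)$ by Proposition \ref{pr:residual}. This contradiction proves the claim.

\smallskip
\emph{Step 3: conclusion.} Let $P_\nu(t,\cdot)$ be the Taylor polynomial in $y$, of degree less than $\nu$, of $\sum_{i\le\nu}\theta_i^2$. By Step 2, for each $t$ there are $\nu\ge2$ and a rational $s>0$ with $(P_\nu(t,\cdot),s,0)\in C_\nu$. By Baire's theorem one pair $(\nu,s)$ serves on a whole piece. We may also assume that each of the functions $\Phi(P_\nu(t,\cdot),s,0)$ vanishes either identically or nowhere on this piece. Put $\theta=\sum_{i\le\nu}\theta_i^2$.

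Let $\mathcal E$ be the ring of smooth germs at a point $x$ of the piece, and let $J=\{h\in\mathcal E:hg\in(f)\mathcal E\}$. Multiplying by test functions, we see that $(f)\mathcal E$ is real, and hence so is $J$. In the same way, Theorem \ref{th:closed} shows that $J$ contains $\theta$ and every germ which is flat on $\Sigma$.

Let $\alpha$ be a homomorphism from $\mathcal E$ to a real closed field with $\alpha(J)=0$. Each germ $\Phi(P_\nu,s,0)$ is either flat on $\Sigma$ or, up to sign, the square of a unit. So $\alpha$ preserves its sign. Also $|\alpha(y)|$ is smaller than every positive real number. By (\ref{eq:cone}) and Taylor's formula for $\theta$,
$$|\alpha(y)|^{\nu-1}\le\alpha(P_\nu(t,y))\le C|\alpha(y)|^\nu$$
with $C\in\R$. This forces $\alpha(y)=0$, and therefore all the coordinates $y_i$ belong to $J$.

The function $g(t,0)$ vanishes on the piece, so it is flat there and belongs to $J$ as well. Hence $g\in J$. Thus $g^2\in(f)\mathcal E$, and so $g\in(f)\mathcal E$. This contradicts $x\in\Sigma$.
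\end{proof}

\begin{theo}\label{th:main}
Let $M$ be a smooth manifold and let $I$ be a finitely generated ideal of $C^\infty(M)$. Then $I$ has the zero property if and only if it is real. In particular, every finitely generated real ideal of $C^\infty(M)$ is closed.
\end{theo}

\begin{proof}
Let $I=(f_1,\dots,f_k)$ be real. Let $U=(-1,1)^n$ be a cube whose closure lies in a chart, and let $S(U)$ be the space of smooth functions on $M$ which vanish outside $U$. The map $t\mapsto t/\sqrt{1+t^2}$, applied to each coordinate, identifies $S(U)$ with $S(\R^n)$ and turns the $f_i$ into elements of $\mathcal O_M$.

We check that $f\cdot S(U)^k$ is a real ideal of $S(U)$. Let $\sum h_i^2=a\cdot f$ in $S(U)$. By \cite[Lemme V.2.4]{tougeron}, finitely many elements of $S(U)$ have a common factor in $S(U)$ which is positive on $U$. Repeated use of this fact gives such a function $\phi$ with $h_i/\phi\in S(U)$ and $a/\phi^2\in S(U)^k$. Then $h_i/\phi\in I$ because $I$ is real, and so $h_i\in f\cdot S(U)^k$.

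By Theorem \ref{th:schwartz}, every function in $S(U)$ which vanishes on the zero set of $I$ belongs to $f\cdot S(U)^k$. A partition of unity subordinate to a locally finite family of such cubes gives the zero property. The remaining assertions are immediate.
\end{proof}

\begin{example}
\begin{itemize}
\item[(a)] Finite generation cannot be omitted. The test functions form a real ideal of $C^\infty(\R^n)$ which is proper and dense.
\item[(b)] Realness cannot be read off the Taylor series. Let $e(x)=e^{-1/x^2}$, with $e(0)=0$, and let $f=y^2-e(x)^2$. A smooth function vanishing on $f^{-1}(0)$ is divisible by $y-e(x)$. By continuity the quotient vanishes on $y=-e(x)$, so the function is divisible by $f$. Thus $(f)$ is real, although its Taylor ideal $(y^2)$ at the origin is not even radical.
\end{itemize}
\end{example}

\end{document}
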